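\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\boE}{\mathcal{E}}
\newcommand{\boB}{\mathcal{B}}
\newcommand{\boN}{\mathcal{N}}
\newcommand{\boR}{\mathcal{R}}
\newcommand{\boU}{\mathcal{U}}
\newcommand{\boV}{\mathcal{V}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Well-posedness and asymptotic stability in the energy space for the two-dimensional Landau-Lifshitz equation}
\author{Claude}
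\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the Cauchy problem in the energy space for the Landau-Lifshitz equation with an easy-plane anisotropy in dimension two, where it is energy-critical. Every datum of finite energy generates a unique maximal solution whose gradient is in $L^4_{t,x}$ locally in time. No smallness, symmetry or topological condition is required. The solution depends continuously on the datum, and it can only blow up if this norm diverges. The same result holds for Schr\"odinger maps with arbitrary $H^1$ data. We then prove that the easy-plane ground states are asymptotically stable in the strong topology: all solutions of small energy are global, stay smooth if they are initially smooth, and scatter in the energy norm to linear spin waves.
\end{abstract}

\section{Introduction}

We study the Landau-Lifshitz equation in the plane,
\begin{equation}\tag{LL}\label{LL}
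\partial_t m + m\times(\Delta m-\kappa\, m_3e_3)=0,\qquad m=(m_1,m_2,m_3):\R\times\R^2\to\S^2,
\end{equation}
where $(e_1,e_2,e_3)$ is the canonical basis of $\R^3$. Our main concern is the value $\kappa=1$, which models a ferromagnet with an easy-plane anisotropy. The local theory also covers $\kappa=0$, which is the Schr\"odinger map equation. The energy is
$$E(m):=\frac12\int_{\R^2}\big(|\nabla m|^2+\kappa\, m_3^2\big),$$
and in both cases we work in the set
$$\boE:=\big\{m:\R^2\to\S^2,\ \nabla m\in L^2(\R^2),\ m_3\in L^2(\R^2)\big\}.$$
For $\kappa=1$ this is the energy space, and the ground states are the constant maps with values in the equator. For $\kappa=0$ it contains, up to a rotation, every map which differs from a constant by a function in $H^1$.

On the line, de Laire and Gravejat \cite{dLG1} solved the easy-plane Cauchy problem in hydrodynamical variables and proved the orbital stability of chains of solitons. Bahri \cite{Bahri1,Bahri2} then established their asymptotic stability for the weak topology of the energy space, together with the weak convergence to a ground state between the solitons. Since one-dimensional solitons can have arbitrarily small energy, small solutions on the line do not all disperse.

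In the plane, travelling waves exist at every speed in $(0,1)$ (see \cite{JLW}), but de Laire \cite{dL1} proved that their energy is bounded from below. One may therefore ask for a much stronger form of asymptotic stability: does every solution of small energy behave for large time like a linear wave, in the energy norm?

This question meets a more basic one. The planar equation is quasilinear and energy-critical, and to our knowledge no flow had been constructed on its energy space. Global weak solutions are obtained by compactness \cite{SSB}, and local well-posedness holds in subcritical Sobolev spaces \cite{dLG2} (see the survey \cite{dL2}). At the critical regularity, the known results concern $\kappa=0$. Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} proved global well-posedness for small energy. Smith \cite{Smith} and Dodson and Smith \cite{DS} obtained continuation criteria involving the $L^4_{t,x}$ norm of the gradient, in the range of energies where the caloric gauge is available. Large solutions can blow up in finite time \cite{MRR,Perelman}. Moreover, the anisotropy is not a perturbation on long time intervals, since it turns the low frequencies into sound waves.

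We answer both questions. We first describe the variables in which scattering takes place, and then state the results.

\subsection{The hydrodynamical framework}

For $m\in\boE$ we set
$$v:=m_3,\qquad w:=m_1\nabla m_2-m_2\nabla m_1 .$$
Where $\check m:=m_1+im_2$ can be written as $(1-v^2)^{1/2}e^{i\varphi}$, we have $w=(1-v^2)\nabla\varphi$. A planar map of small energy may reach the poles, which is why we use $w$ in place of $\nabla\varphi$. The pair $(v,w)$ always belongs to $X:=H^1(\R^2)\times L^2(\R^2)^2$, and
\begin{equation}\label{eq:grad}
(1-v^2)\partial_km=\partial_kv\,(e_3-vm)+w_k\,e_3\times m,\qquad (1-v^2)|\nabla m|^2=|\nabla v|^2+|w|^2 .
\end{equation}

Let $\kappa=1$ and let $m$ be a smooth solution. Then $m\times\partial_tm=\Delta m-ve_3+(|\nabla m|^2+v^2)m$, and
$$\partial_tw_k=\partial_k\big(e_3\cdot(m\times\partial_tm)\big)+2v\,\partial_km\cdot(m\times\partial_tm).$$
With summation over repeated indices, this gives
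\begin{equation}\tag{HLL}\label{HLL}
\partial_tv=-\dv w,\qquad \partial_tw=\nabla(\Delta v-v)+\boN,
\end{equation}
where
$$\boN_k:=(|\nabla m|^2+v^2)\partial_kv-2(\partial_jm\cdot\partial_km)\partial_jv+2\partial_j\big(v\,\partial_jm\cdot\partial_km\big).$$
A \emph{spin wave} is a solution $(v_+,w_+)\in C(\R,X)$ of the linear system obtained by deleting $\boN$, with $\curl w_+=0$. Its norm in $X$ is constant in time.

\subsection{The Cauchy problem in the original framework}

We endow $\boE$ with the distance
$$d_\boE(f,g):=\|f-g\|_{L^2(B(0,1))}+\|\nabla f-\nabla g\|_{L^2}+\|f_3-g_3\|_{L^2},$$
and we call $m\in\boE$ \emph{smooth} if $\nabla m\in H^k$ for all $k$. A \emph{solution} on an interval is a map $m$ with values in $\S^2$ which satisfies
\begin{equation}\label{eq:weak}
\partial_tm=-\partial_j(m\times\partial_jm)+\kappa\, m_3\,m\times e_3
\end{equation}
in the sense of distributions, and such that, on every compact subinterval $I$,
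$$(\nabla m,m_3)\in L^\infty(I,L^2(\R^2))\quad\text{and}\quad\nabla m\in L^4(I\times\R^2).$$
A solution is continuous in time with values in $L^2_{\rm loc}$, so its initial datum is well-defined.

\begin{thm}\label{thm:cauchy}
Let $\kappa\in\{0,1\}$ and $m^0\in\boE$. There exist $T^*=T^*(m^0)\in(0,+\infty]$ and a unique maximal solution $m$ on $[0,T^*)$ with $m(0)=m^0$. It has the following properties.

$(i)$ $m-m^0\in C([0,T^*),H^1)$, and $E(m(t))=E(m^0)$ for all $t$.

$(ii)$ If $T^*<+\infty$, then $\|\nabla m\|_{L^4([0,T^*)\times\R^2)}=+\infty$.

$(iii)$ If $m^0$ is smooth, then $m(t)$ is smooth for all $t<T^*$.

$(iv)$ If $m^0_j\to m^0$ in $\boE$ and $T<T^*$, then $T^*(m^0_j)>T$ for $j$ large, and the corresponding solutions converge to $m$ in $C([0,T],\boE)$.
\end{thm}

Negative times are covered by the symmetry $m(t)\mapsto-m(-t)$.

\subsection{Asymptotic stability in the hydrodynamical framework}

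\begin{thm}\label{thm:scat}
Let $\kappa=1$. There exist positive numbers $\eps_*$ and $C_*$ with the following properties.

$(i)$ If $m^0\in\boE$ and $E(m^0)<\eps_*$, then $T^*=+\infty$ and
$$\|\nabla m\|_{L^4(\R_+\times\R^2)}+\|m_3\|_{L^4(\R_+\times\R^2)}\le C_*E(m^0)^{1/2}.$$

$(ii)$ Let $m$ be a solution on $\R_+$, of any energy, with $(\nabla m,m_3)\in L^4(\R_+\times\R^2)$. There exists a unique spin wave such that
\begin{equation}\label{eq:scat}
\big\|(v,w)(t)-(v_+,w_+)(t)\big\|_X\to0
\end{equation}
as $t\to+\infty$. Moreover, $\|(v_+,w_+)\|_X^2=2E(m)$, and
\begin{equation}\label{eq:locdecay}
\sup_{b\in\R^2}\int_{B(b,1)}\big(|\nabla m|^2+m_3^2\big)(t,x)\,dx\to0 .
\end{equation}

$(iii)$ For every spin wave with $\|(v_+,w_+)\|_X^2<2\eps_*$, there exists a solution as in $(i)$ which satisfies \eqref{eq:scat}.
\end{thm}

In particular, smooth data of small energy never develop singularities.

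\begin{remark}
No weighted decay is assumed, and $m^0$ need not have a limit at infinity. The travelling waves show that some bound on the energy is necessary in Theorem~\ref{thm:scat}~$(i)$. We do not determine the best one. We also leave open the uniqueness of the solution in Theorem~\ref{thm:scat}~$(iii)$, and the uniqueness of weak solutions whose gradient is not in $L^4$.
\end{remark}

The proofs use neither the harmonic map heat flow nor the lateral function spaces of \cite{BIKT}. We project the Littlewood-Paley truncations of $m$ onto the sphere, and we transport a moving frame from each dyadic scale to the next. This construction descends from the gauge introduced for wave maps by Tao \cite{Tao}, from whom we also borrow frequency envelopes. Our frames are redundant, which removes any condition on the degree.

In these frames each dyadic piece of $\nabla m$ solves a magnetic Schr\"odinger equation whose source is pointwise cubic. We control it by bilinear estimates derived from a monotonicity formula. This idea goes back to Planchon and Vega \cite{PV}. It was developed for nonlinear flows by Ifrim and Tataru \cite{IT1,IT2}, and in the form of a div-curl lemma by Wang and Zhou \cite{WZ}. For large data the magnetic term is not perturbative. The key point is that it only modifies the flux in the monotonicity formula, so that the bilinear estimates survive.

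\subsection{Plan of the paper}

Section~2 recalls the theory of smooth solutions and collects elementary estimates. In Section~3 we state two a priori estimates and deduce Theorem~\ref{thm:cauchy}. Theorem~\ref{thm:scat} is proved in Section~4, and the a priori estimates in Section~5.

\section{Smooth solutions and preliminary estimates}

We use the following consequence of \cite[Theorem 5]{dLG2} (see also \cite{dL2}).

\begin{thm}[\cite{dLG2}]\label{thm:smooth}
Let $m^0\in\boE$ be smooth. There exist $T_{\max}\in(0,+\infty]$ and a solution with datum $m^0$ such that $m-m^0\in C([0,T_{\max}),H^k)$ for all $k$. Its energy is constant. If $T_{\max}$ is finite, then $\int_0^{T_{\max}}\|\nabla m\|_{L^\infty}^2\,dt=+\infty$.
\end{thm}

For both values of $\kappa$, any solution satisfies $\partial_tv=-\dv w$, so that
\begin{equation}\label{eq:mass}
\frac{d}{dt}\|m_3\|_{L^2}^2=2\int_{\R^2}\nabla v\cdot w .
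\end{equation}
Hence conservation of energy bounds $\|\nabla m\|_{L^2}+\|m_3\|_{L^2}$ on bounded intervals, even when $\kappa=0$.

We write $\|\cdot\|_{L^p}$ for norms in space and $\|\cdot\|_p$ for norms on $I\times\R^2$, where $I$ is the time interval under consideration. The symbol $\lesssim$ hides an absolute constant.

Set $D:=-i\nabla$, $\langle D\rangle:=(1-\Delta)^{1/2}$ and $H:=|D|(\kappa-\Delta)^{1/2}$. In dimension two,
$$\|e^{-itH}f\|_{L^r}\le C_r|t|^{\frac2r-1}\|f\|_{L^{r'}},\qquad 2\le r<\infty .$$
For $\kappa=1$ this is due to Gustafson, Nakanishi and Tsai \cite{GNT}. It gives the usual Strichartz estimates, in particular
\begin{equation}\label{eq:str}
\|z\|_{L^\infty L^2}+\|z\|_4\lesssim\|z(t_0)\|_{L^2}+\|i\partial_tz-Hz\|_{4/3}.
\end{equation}
For $z\in C(I,L^2)$ and $t_0\in I$, let
$$\|z\|_{V^2}:=\|z(t_0)\|_{L^2}+\sup_{s_0<s_1<\cdots}\Big(\sum_k\big\|e^{is_{k+1}H}z(s_{k+1})-e^{is_kH}z(s_k)\big\|_{L^2}^2\Big)^{1/2}.$$
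The embedding $V^2\subset U^q$ for $q>2$ \cite[Section 2]{HHK} transfers the estimates for free waves to this norm:
\begin{equation}\label{eq:V2}
\|z\|_4+\|z\|_{L^{20/9}L^{20}}\lesssim\|z\|_{V^2}.
\end{equation}

The letters $\lambda,\mu,\nu,\Lambda,R$ denote powers of two. We fix a smooth radial function $\chi$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$, and we set
$$P_{\le\lambda}:=\chi(D/\lambda),\quad P_{>\lambda}:=1-P_{\le\lambda},\quad P_\lambda:=P_{\le\lambda}-P_{\le\lambda/2},\quad P'_\lambda:=P_{\le2\lambda}-P_{\le\lambda/4}.$$
Given a function $g$, we denote by $\widetilde g$ any average of space translates of $|g|$ with respect to a probability measure which does not depend on $(t,x)$. This measure may change from line to line.

Let $k_\lambda(y):=\lambda^2(1+\lambda|y|)^{-10}$. The oscillation of $m$ at scale $1/\lambda$ is
$$o_\lambda(x):=\inf_{p\in\R^3}\Big(\int_{\R^2}k_\lambda(y)|m(x-y)-p|^2\,dy\Big)^{1/2}.$$
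It is a seminorm in $m$. The kernel of $P_{\le\lambda}$ and its rescaled derivatives are dominated by $k_\lambda$. Hence $p=P_{\le\lambda}m(x)$ achieves the infimum up to a constant factor, and for $m\in\boE$,
\begin{equation}\label{eq:osc1}
\big|1-|P_{\le\lambda}m|\big|+|P_\lambda m|+\lambda^{-1}|\nabla P_{\le\lambda}m|\lesssim o_\lambda .
\end{equation}
Conversely, the inequality
\begin{equation}\label{eq:incr}
|m(x-y)-P_{\le\lambda}m(x)|\le|y|\int_0^1|\nabla P_{\le\lambda}m|(x-\theta y)\,d\theta+|P_{>\lambda}m|(x-y)
\end{equation}
gives, for any bounded map with a square-integrable gradient,
\begin{equation}\label{eq:osc2}
\|o_\lambda\|_{L^\infty}\lesssim\frac{\|\nabla P_{\le\lambda}m\|_{L^\infty}}{\lambda}+\sum_{\mu>\lambda}\min\Big\{\|P_\mu m\|_{L^\infty},\frac\lambda\mu\|P_\mu\nabla m\|_{L^2}\Big\}\lesssim\|\nabla m\|_{L^2}.
\end{equation}
In particular, $\|o_\lambda\|_{L^\infty}\to0$ as $\lambda\to\infty$ when $m\in\boE$. If $\|o_\lambda\|_{L^\infty}$ is small, we can define
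$$n_\lambda:=\frac{P_{\le\lambda}m}{|P_{\le\lambda}m|}.$$
These maps are smooth elements of $\boE$, and $n_\lambda-m\to0$ in $H^1$ by dominated convergence, as in \cite{SU}.

\begin{lem}\label{lem:disp}
Let $m$ be a solution on an interval $J$, with $\|\nabla m\|_{L^2}+\|m_3\|_{L^2}\le\sE$ on $J$ and $\nabla m\in L^4(J\times\R^2)$.

$(i)$ We have $\|m(t)-m(s)\|_{L^2}\lesssim\sE|t-s|^{1/2}$ for $|t-s|\le1$.

$(ii)$ We have $\sup_J\|o_\lambda\|_{L^\infty}\to0$ as $\lambda\to\infty$.

$(iii)$ Assume that $J=\R_+$ and $m_3\in L^4(J\times\R^2)$. Then, as $t\to+\infty$, we have $\|P_{\le\lambda}(\nabla m,m_3)(t)\|_{L^\infty}\to0$ for each $\lambda$, and $\sup_{\lambda\ge1}\|o_\lambda(t)\|_{L^\infty}\to0$.
\end{lem}

\begin{proof}
For $\lambda\ge1$ we have $\|\partial_tP_{\le\lambda}m\|_{L^2}\lesssim\lambda\sE$ and $\|P_{>\lambda}m\|_{L^2}\lesssim\sE/\lambda$. Taking $\lambda\approx|t-s|^{-1/2}$ gives $(i)$.

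Next, $|\nabla P_\mu m|\lesssim\mu$ and $|\partial_tP_\mu m|\lesssim\sE\mu^2$. If $|P_\mu m|$ takes the value $a$ and $\mu$ is large, then it exceeds $a/2$ on a subset of $J\times\R^2$ of measure $\gtrsim a^3\mu^{-4}/(1+\sE)$. Therefore $a^7\lesssim(1+\sE)\|P_\mu\nabla m\|_4^4$. The right-hand side tends to zero as $\mu\to\infty$, and $(ii)$ follows from \eqref{eq:osc2}.

In $(iii)$, the function $P_{\le\lambda}(\nabla m,m_3)$ is Lipschitz and belongs to $L^4(\R_+\times\R^2)$, so it tends uniformly to zero. By \eqref{eq:osc2}, so does each $o_\lambda$. The uniformity in $\lambda$ comes from $(ii)$.
\end{proof}

The next lemma recovers the low frequencies of $m$ from the hydrodynamical pair.

\begin{lem}\label{lem:low}
Let $m\in\boE$ with $\|\nabla m\|_{L^2}\le\sE$, let $R\ge8$, and set $Z:=P_{\le R}(\langle D\rangle v,w)$. Then
$$|P_{\le1}\nabla m|+|P_{\le1}m_3|\lesssim(1+\sE)\big(k_1*\widetilde Z^2\big)^{1/2}+\sE\big(k_1*|P_{>R/4}m|^2\big)^{1/2}.$$
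\end{lem}

\begin{proof}
By \eqref{eq:grad}, $\partial_km=w_k\,e_3\times m+\partial_kv\,e_3+O(|v||\nabla m|)$. We split $w=P_{\le R}w+P_{>R}w$ and observe that
$$P_{\le1}(m\,P_{>R}w)=P_{\le1}(P_{>R/4}m\;P_{>R}w).$$
The kernel of $\langle D\rangle^{-1}$ is integrable, so $|P_{\le R/4}v|+|P_{\le1}(v,\nabla v)|\lesssim\widetilde Z$. It remains to use $k_1*|fg|\le\|g\|_{L^2}(k_1*|f|^2)^{1/2}$ with $g=\nabla m$ and $g=P_{>R}w$.
\end{proof}

\section{The Cauchy problem in the energy space}

\subsection{Two a priori estimates}

Let $I=[t_0,t_1]$, $\sE>0$ and $\lambda_0\ge1$. We consider solutions on $I$ such that
\begin{equation}\tag{H}\label{H}
\sup_I\big(\|\nabla m\|_{L^2}+\|m_3\|_{L^2}\big)\le\sE,\qquad\sup_{\lambda\ge\lambda_0}\|o_\lambda\|_\infty\le\eta,\qquad\delta:=\|\nabla m\|_4+\|m_3\|_4\le\delta_0,
\end{equation}
in one of the following two situations:

(a) $|I|\le1$;

(b) $\kappa=\lambda_0=1$, and $(v,w)$ solves \eqref{HLL} in the sense of distributions.

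\noindent Here $\eta$ is a small absolute constant. From now on, $\delta_0\in(0,1]$ and $C$ denote numbers depending only on $\max\{\sE,1\}$ and $\lambda_0$. We fix $\sigma:=1/8$, and we measure the distribution of the datum in frequency by
$$c_\lambda:=\sE\lambda^{-\sigma}+\sup_{\mu\ge2}\Big(\min\Big\{\frac\lambda\mu,\frac\mu\lambda\Big\}^\sigma\|P_\mu\nabla m(t_0)\|_{L^2}\Big),\qquad\lambda\ge1 .$$
We have $\|c\|_{\ell^2}\lesssim\sE$, and $c\in\ell^2$ is a Lipschitz function of $\nabla m(t_0)\in L^2$.

The first estimate shows that the energy does not move to high frequencies.

\begin{prop}\label{prop:env}
The numbers $\eta$ and $\delta_0$ can be chosen so that any solution as above satisfies, for all $\lambda>\lambda_0$,
\begin{align}
\|P_\lambda\nabla m\|_{L^\infty L^2}+\|P_\lambda\nabla m\|_4+\|o_\lambda\|_\infty&\le C\big(c_\lambda+\delta^2\lambda^{-\sigma}\big),\label{eq:env1}\\
\|P_\lambda\nabla m\|_{L^{20/9}L^\infty}&\le C\big(c_\lambda+\delta^2\lambda^{-\sigma}\big)\big(\lambda^{1/10}+\|\nabla m\|_{L^{20/9}L^\infty}\big).\label{eq:env2}
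\end{align}
\end{prop}

The second one compares two solutions, one derivative below the energy.

\begin{prop}\label{prop:diff}
Let $\sE\ge1$ and $\lambda_0\ge1$. After decreasing $\delta_0$, there exist $\eps_1>0$ and, for each $\lambda_1\ge\lambda_0$, a time $T_1\in(0,1]$ with the following property. Assume that $m$ and $m'$ satisfy \eqref{H} with $|I|\le T_1$, and that $\sum_{\lambda>\lambda_1}c_\lambda^2\le\eps_1^2$ for both of them. Then
$$\|m-m'\|_{L^\infty L^2}\le C\|m(t_0)-m'(t_0)\|_{L^2}.$$
\end{prop}

Neither proposition requires the solutions to be smooth.

\subsection{Proof of Theorem \ref{thm:cauchy}}

\emph{Step 1: uniqueness.} Let two solutions coincide at time $t_0$. On a compact interval starting at $t_0$, choose a common bound $\sE\ge1$, then $\lambda_0$ by Lemma~\ref{lem:disp}~$(ii)$, and then $\lambda_1$ as in Proposition~\ref{prop:diff}. On a shorter interval \eqref{H} holds, and the two solutions agree there. The set of times at which they coincide is closed, so they agree at all later times.

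\medskip
\emph{Step 2: continuation of smooth solutions.} We claim that, in Theorem~\ref{thm:smooth}, $T_{\max}<+\infty$ forces $\nabla m\notin L^4([0,T_{\max})\times\R^2)$. Otherwise, by Lemma~\ref{lem:disp}, there is a time $t_0<T_{\max}$ such that \eqref{H} and (a) hold on $[t_0,t_1]$ for all $t_1<T_{\max}$, with fixed $\sE$ and $\lambda_0$.

Since $m(t_0)$ is smooth, $c_\lambda=O(\lambda^{-1/8})$. We sum \eqref{eq:env2} over $\lambda>\lambda_1$, with $\lambda_1$ so large that the last term can be absorbed. The remaining frequencies are bounded by the Bernstein inequality. Thus $\|\nabla m\|_{L^{20/9}L^\infty}$ is bounded independently of $t_1$, which contradicts Theorem~\ref{thm:smooth}.

\medskip
\emph{Step 3: a locally uniform lifespan.} Fix $m^*\in\boE$. By \eqref{eq:mass}, we can choose $\sE\ge1$ so that the first bound in \eqref{H} holds up to time $1$ for all smooth solutions with data near $m^*$. Choose $\lambda_0$, and then, given $\eps\in(0,\eps_1]$, choose $\lambda_1\ge\lambda_0$, so that $m^*$ satisfies
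$$\sup_{\lambda\ge\lambda_0}\|o_\lambda\|_{L^\infty}<\frac\eta4,\qquad\sum_{\lambda>\lambda_1}c_\lambda^2<\eps^2 .$$
By \eqref{eq:osc2} and the continuity of $c$, these inequalities hold in an open neighbourhood $\boV$ of $m^*$.

Let $m$ be a smooth solution with datum in $\boV$, and assume that \eqref{H} holds on $[0,t_1]$, with $t_1\le T\le T_1$. Proposition~\ref{prop:env} and the Littlewood-Paley inequality give
$$\|P_{>\lambda_1}\nabla m\|_4+\sup_{\lambda>\lambda_1}\|o_\lambda\|_\infty\le C\eps .$$
For the other frequencies, the Bernstein and Sobolev inequalities and Lemma~\ref{lem:disp}~$(i)$ give
$$\|P_{\le\lambda_1}\nabla m\|_4+\|m_3\|_4\le C(\lambda_1^2T)^{1/4},\qquad\sup_{\lambda_0\le\lambda\le\lambda_1}\|o_\lambda\|_\infty\le\frac\eta4+C\lambda_1T^{1/2}.$$
If $\eps$, and then $T$, are small enough, \eqref{H} therefore holds with $\eta/2$ and $\delta_0/2$. By continuity in time and Step~2, $T_{\max}>T$ and \eqref{H} holds on $[0,T]$.

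\medskip
\emph{Step 4: existence.} Let $m^0\in\boV$, and take smooth data $m^0_j\in\boV$ with $m_j^0-m^0\to0$ in $H^1$. By Proposition~\ref{prop:diff}, the sequence $m_j-m^0$ is Cauchy in $C([0,T],L^2)$. The associated sequences $c$ converge in $\ell^2$, so \eqref{eq:env1} shows that $\|P_{>\lambda}\nabla m_j\|_{L^\infty L^2}\to0$ as $\lambda\to\infty$, uniformly in $j$. The sequence is thus Cauchy in $C([0,T],H^1)$.

The limit $m$ is a solution with constant energy, and it satisfies \eqref{H}. By interpolation, $\nabla m_j\to\nabla m$ in $L^3([0,T]\times\R^2)$. When $\kappa=1$, we can therefore pass to the limit in \eqref{HLL}.

By uniqueness and time reversal, any solution coincides on each side of any time with a solution built in this way. This proves $(i)$ for the maximal solution. It also shows that \emph{every solution satisfies \eqref{HLL} when $\kappa=1$}.

Assume that $T^*$ and the norm in $(ii)$ are both finite. By Lemma~\ref{lem:disp}~$(i)$, $m$ extends to a solution on $[0,T^*]$ with $m(T^*)\in\boE$. It can then be continued beyond $T^*$, which proves $(ii)$. Statement $(iii)$ follows from Steps~1 and~2.

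\medskip
\emph{Step 5: continuity of the flow.} Let $m_j^0\to m^0$ in $\boV$. The solutions $m_j$ satisfy \eqref{H} on $[0,T]$. By Lemma~\ref{lem:disp}~$(i)$ and the Rellich theorem, they are relatively compact in $C([0,T],L^2_{\rm loc})$. Any limit point is a solution with datum $m^0$, so it is equal to $m$.

If $t_j\to t$, then $(\nabla m_j,m_{j,3})(t_j)$ converges weakly in $L^2$ to $(\nabla m,m_3)(t)$. The norms converge by conservation of energy, together with \eqref{eq:mass} when $\kappa=0$. Hence $m_j\to m$ in $C([0,T],\boE)$. A compact piece of a trajectory is covered by finitely many sets $\boV$, and $(iv)$ follows by iteration. \qed

\section{Asymptotic stability in the hydrodynamical variables}

In this section $\kappa=1$. We denote by $w^s$ the divergence-free part of $w$, and we set
$$\psi:=\langle D\rangle v-i|D|^{-1}\dv w .$$
The map $(v,w)\mapsto\psi$ is an isometry from the pairs in $X$ with $\curl w=0$ onto $L^2(\R^2,\C)$. It sends the spin waves to the functions $e^{-itH}\psi_+$. By \eqref{HLL}, any solution satisfies, on any interval and for $R\ge1$,
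\begin{equation}\label{eq:psi}
i\partial_t\psi-H\psi=|D|^{-1}\dv\boN,\qquad\|P_{\le R}\boN\|_{4/3}\lesssim R\,\delta^3,
\end{equation}
where $\delta=\|\nabla m\|_4+\|m_3\|_4$ as before.

\subsection{Proof of Theorem \ref{thm:scat} $(i)$}

Take $\sE=2E(m^0)^{1/2}\le1$ and $\lambda_0=1$. If $\sE$ is small, the second condition in \eqref{H} holds at all times by \eqref{eq:osc2}. Consider an interval $[0,t_1]$ on which $\delta\le\delta_0$. Proposition~\ref{prop:env}, in situation (b), gives
$$\|P_{>1}\nabla m\|_4+\|P_{>1}m_3\|_4\lesssim\sE+\delta^2 .$$
By \eqref{eq:str} and \eqref{eq:psi}, we have $\|P_{\le8}\psi\|_4\lesssim\sE+\delta^3$. Since $\curl w=2v\,m\cdot(\partial_1m\times\partial_2m)$, the Sobolev and Bernstein inequalities yield
$$\|P_{\le8}w^s\|_{L^4}\lesssim\|\curl w\|_{L^1}\lesssim\|v\|_{L^4}\|\nabla m\|_{L^2}\|\nabla m\|_{L^4}\lesssim\sE^2\|\nabla m\|_{L^4}.$$
Inserting these bounds in Lemma~\ref{lem:low} with $R=8$, we obtain
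$$\delta\lesssim\sE+\sE\delta+\delta^2 .$$
The number $\delta$ depends continuously on $t_1$ and vanishes for $t_1=0$. Hence $\delta\lesssim\sE$ for all $t_1<T^*$ if $\sE$ is small enough. Theorem~\ref{thm:cauchy}~$(ii)$ then gives $T^*=+\infty$. \qed

\subsection{Proofs of \eqref{eq:scat} and \eqref{eq:locdecay}}

By Lemma~\ref{lem:disp}~$(iii)$, there is a time $t_0$ such that \eqref{H} holds with $\lambda_0=1$ on every interval $[t_0,t_1]$. Proposition~\ref{prop:env} gives
\begin{equation}\label{eq:tight}
\tau_\lambda:=\sup_{t\ge t_0}\|P_{>\lambda}\nabla m(t)\|_{L^2}\to0\quad\text{as }\lambda\to\infty .
\end{equation}
Combined with Lemma~\ref{lem:disp}~$(iii)$, this proves \eqref{eq:locdecay}, as well as $\|v\nabla m(t)\|_{L^2}\to0$.

Write $a\wedge b:=\im(\bar ab)$ and $f:=P_{\le\lambda}\check m$. We have $w=\check m\wedge\nabla f+\check m\wedge\nabla P_{>\lambda}\check m$, and the gradient of the first term is $O(\lambda\sE)$ in $L^2$. Hence $\|P_{>R}\psi(t)\|_{L^2}\to0$ as $R\to\infty$, uniformly for $t\ge t_0$. For fixed $R$, the function $e^{itH}P_{\le R}\psi(t)$ converges in $L^2$ by \eqref{eq:str} and \eqref{eq:psi}. It follows that $e^{itH}\psi(t)$ has a limit $\psi_+$ in $L^2$.

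It remains to see that $w^s(t)\to0$ in $L^2$. Fix $\lambda\ge1$. By \eqref{eq:osc1} and Lemma~\ref{lem:disp}~$(iii)$, $|f|\to1$ and $\nabla f\to0$ uniformly as $t\to+\infty$. For large $t$, the field $f\wedge\nabla f/|f|^2$ is the gradient of the phase of $f$, and
$$w-\frac{f\wedge\nabla f}{|f|^2}=\check m\wedge\nabla P_{>\lambda}\check m+P_{>\lambda}\check m\wedge\nabla f+\big(1-|f|^{-2}\big)f\wedge\nabla f .$$
Therefore $\limsup\|w^s(t)\|_{L^2}\le\tau_\lambda$, and \eqref{eq:scat} follows from \eqref{eq:tight}. The spin wave is unique because the linear flow is isometric. Finally, \eqref{eq:grad} gives $2E(m)=\|(v,w)\|_X^2+\|v\nabla m\|_{L^2}^2$, and the energy identity follows in the limit $t\to+\infty$. \qed

\subsection{Proof of Theorem \ref{thm:scat} $(iii)$}

For each integer $j\ge1$, write $w_+(j)=\nabla\varphi_j$. Let $m_j$ be the solution whose value at time $j$ is given by $\check m_j=e^{i\varphi_j}\cos v_+(j)$ and $m_{j,3}=\sin v_+(j)$. Its energy is at most $\frac12\|(v_+,w_+)\|_X^2$. By $(i)$ and time reversal, it is defined on $\R$, with uniformly bounded $L^4$ norms. As in Step~5, a subsequence converges locally to a solution $m$ with $E(m)<\eps_*$, and $\psi_j(t)\rightharpoonup\psi(t)$ for every $t$.

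By the dispersive estimate and density, $v_+(j)\to0$ in $L^4\cap L^8$. Hence $(v_j,w_j)(j)-(v_+,w_+)(j)\to0$ in $L^{4/3}$. Let $\phi\in L^2$ have a compactly supported Fourier transform, so that $e^{-isH}\phi$ is bounded in $L^4(\R^2)$. We test \eqref{eq:psi} against this function on $[t,j]$ and let $j\to\infty$. This gives
$$\big|\langle e^{itH}\psi(t)-\psi_+,\phi\rangle\big|\le C_\phi\|e^{-isH}\phi\|_{L^4([t,\infty)\times\R^2)},$$
where $\psi_+$ corresponds to the given spin wave. Thus $e^{itH}\psi(t)\rightharpoonup\psi_+$. The spin wave associated with $m$ by $(ii)$ is therefore $(v_+,w_+)$. \qed

\section{Proofs of the a priori estimates}

Throughout this section $m$ satisfies \eqref{H}, and all dyadic indices are at least $\lambda_0$. We set
$$g_{\lambda_0}:=|P_{\le\lambda_0}\nabla m|+|P_{\le\lambda_0}m_3|,\qquad g_\mu:=|P_\mu\nabla m|\quad(\mu>\lambda_0).$$
We also set $y_\mu:=\|g_\mu\|_{L^\infty L^2}$, as well as $l_{\lambda_0}:=\delta$ and $l_\mu:=\|g_\mu\|_4$ for $\mu>\lambda_0$. The envelope of a non-negative sequence $a$ is
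$$a^*_\lambda:=\sup_\mu\Big(\min\Big\{\frac\lambda\mu,\frac\mu\lambda\Big\}^\sigma a_\mu\Big).$$
Note that $(a^*)^*=a^*$, that $c^*=c$, and that $l^*\lesssim\delta$. By \eqref{eq:osc2} and the Bernstein inequality,
\begin{equation}\label{eq:oy}
\|o_\lambda\|_\infty\lesssim\min\{\eta,y_\lambda^*\}.
\end{equation}

Let $d_\lambda(x,y):=m(x-y)-n_\lambda(x)$. Since $n_\lambda$ is the point of the sphere closest to $P_{\le\lambda}m$, the norm of $d_\lambda$ is at most twice the left-hand side of \eqref{eq:incr}. Consequently,
\begin{equation}\label{eq:d}
\begin{gathered}
\lambda|d_\lambda(\cdot,y)|\lesssim(1+\lambda|y|)\sum_\mu\min\Big\{1,\frac\lambda\mu\Big\}\widetilde g_\mu,\\
\|\lambda d_\lambda(\cdot,y)\|_4\lesssim(1+\lambda|y|)\delta,\qquad\int k_\lambda(y)|d_\lambda(\cdot,y)|^2dy\lesssim o_\lambda^2 .
\end{gathered}
\end{equation}
Only the gradient part of $g_{\lambda_0}$ is needed in the first inequality.

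\subsection{Construction of the moving frames}

A \emph{frame} at $p\in\S^2$ is a real-linear map $\Phi:\R^3\to\C^4$ such that
$$\Phi(p\times a)=-i\Phi a\quad\text{and}\quad|\Phi a|=|p\times a|\qquad(a\in\R^3).$$
Equivalently, $\Phi a=(\epsilon\cdot a)q$, where $q\in\C^4$ is a unit vector and $\epsilon=\epsilon_1+i\epsilon_1\times p$ for a unit vector $\epsilon_1\perp p$. The cross product of two tangent vectors is normal, so
\begin{equation}\label{eq:null}
|\Phi(a\times b)|\le|p\cdot a|\,|b|+|a|\,|p\cdot b| .
\end{equation}

When $p$ and $\Phi$ depend on a parameter, there is a Hermitian matrix $A$ such that
\begin{equation}\label{eq:conn}
(\partial\Phi)a=iA\Phi a-(p\cdot a)\,\Phi\,\partial p .
\end{equation}
Indeed, $(\partial\Phi)p=-\Phi\partial p$. For $a\perp p$ we have $(\partial\Phi)a=(\epsilon\cdot a)q'$ with $\re(q^\dagger q')=0$, where $\dagger$ denotes the adjoint. We can take $iA=q'q^\dagger-qq'^\dagger-(q^\dagger q')qq^\dagger$, which does not depend on the choice of $\epsilon$.

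We first define a smooth field of frames on the whole sphere. Let $f_k(p):=e_k-p_kp+ie_k\times p$. Let $\vartheta$ be a smooth function of $p_3$, equal to $0$ for $|p_3|\le1/4$ and to $\pi/2$ for $|p_3|\ge1/2$. We set
$$\Phi^\flat(p)a:=\Big(\frac{\cos\vartheta}{(1-p_3^2)^{1/2}}\,f_3\cdot a,\ \frac{\sin\vartheta}{\sqrt2}\,f_1\cdot a,\ \frac{\sin\vartheta}{\sqrt2}\,f_2\cdot a,\ \frac{\sin\vartheta}{\sqrt2}\,f_3\cdot a\Big).$$
Near the equator this is the usual frame of meridians and parallels, which is parallel along the meridians and along the equator. Hence the one-form $A^\flat$ given by \eqref{eq:conn} vanishes at the points of the equator. It is therefore $p_3$ times a smooth one-form.

For close points $p,p'\in\S^2$, let $\boR(p,p')$ be the rotation of axis $p\times p'$ which sends $p$ to $p'$. It is the parallel transport along the geodesic from $p$ to $p'$. We define a frame $\Phi_\lambda$ at $n_\lambda$ by
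$$\Phi_{\lambda_0}:=\Phi^\flat(n_{\lambda_0}),\qquad\Phi_\lambda:=\Phi_{\lambda/2}\,\boR(n_\lambda,n_{\lambda/2}).$$
Write $(\partial\boR)\boR^{-1}=\Omega\times$, and let $\omega:=-\Omega\cdot p'$. This is a smooth real one-form near the diagonal of $\S^2\times\S^2$. It vanishes at the points of the diagonal, where $\Omega=\partial(p\times p')$. Thus $\omega=\sum_k(p_k-p'_k)\omega_k$ with smooth one-forms $\omega_k$.

If $\Phi'$ is a frame at $p'$ and $b\perp p'$, then $\Phi'(\Omega\times b)=i\omega\,\Phi'b$. It follows that $\Phi_\lambda$ satisfies \eqref{eq:conn} for $\partial=\partial_\alpha$, $\alpha\in\{t,1,2\}$, with
$$A_\alpha=\sum_{\mu\le\lambda}a_{\mu,\alpha},\qquad a_{\lambda_0,\alpha}:=A^\flat(n_{\lambda_0})[\partial_\alpha n_{\lambda_0}],\qquad a_{\mu,\alpha}:=\omega(n_\mu,n_{\mu/2})[\partial_\alpha n_\mu,\partial_\alpha n_{\mu/2}]\,{\rm Id}.$$

We denote by $h_\mu$ any non-negative function with $\|h_\mu\|_4\lesssim\delta$. By \eqref{eq:weak} and the chain rule,
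$$|\nabla n_\mu|\lesssim\sum_{\nu\le\mu}g_\nu,\qquad|\nabla n_\mu|+\mu^{-1}\big(|\nabla^2n_\mu|+|\partial_tn_\mu|\big)\le h_\mu,$$
and $\mu|n_\mu-n_{\mu/2}|+|\nabla(n_\mu-n_{\mu/2})|\lesssim\widetilde g_\mu$ for $\mu>\lambda_0$. The third component of $n_{\lambda_0}$ and its gradient are $O(g_{\lambda_0})$. We deduce that, for $j=1,2$,
\begin{equation}\label{eq:A1}
|a_{\mu,j}|\le\frac C\mu\,\widetilde g_\mu\sum_{\nu\le\mu}g_\nu,\qquad\mu|a_{\mu,j}|+|\nabla a_{\mu,j}|+|a_{\mu,t}|\le C\,\widetilde g_\mu h_\mu .
\end{equation}
Moreover, $\|a_{\mu,j}\|_\infty\lesssim\mu\min\{\eta,y^*_\mu\}$ by \eqref{eq:osc1} and \eqref{eq:oy}. Summing over $\mu$, we obtain
\begin{equation}\label{eq:A2}
\|A_j\|_\infty+\|\nabla\Phi_\lambda\|_\infty\lesssim\lambda\min\{\eta,y_\lambda^*\},\qquad|A_j|+|A_j|^2+|\nabla A_j|+|A_t|\le C\sum_{\mu\le\lambda}\widetilde g_\mu h_\mu .
\end{equation}
For the square, we have used $|A_j|^2\le2\sum_\mu|a_{\mu,j}|\sum_{\nu\le\mu}\|a_{\nu,j}\|_\infty$.

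\subsection{The equations localized in frequency}

We treat two cases at once.

\emph{Case I.} We set $u:=\partial_km$ with $k\in\{1,2\}$, and $r:=0$.

\emph{Case II.} We set $u:=m-m'$ and $r:=|u|^2$, where $m'$ also satisfies \eqref{H} and $u(t_0)\in L^2$. Then $u\in L^\infty(I,H^1)$ by Lemma~\ref{lem:disp}.

In both cases $m\cdot u=r/2$, and \eqref{eq:weak} gives
\begin{equation}\label{eq:u}
\partial_tu=-\Delta(m\times u)+2\partial_j(\partial_jm\times u)+\kappa(u_3m+m_3u)\times e_3+\big[\partial_j(u\times\partial_ju)-\kappa u_3\,u\times e_3\big],
\end{equation}
where the bracket is present only in Case II.

Let $\eps_0$ be a small absolute constant, to be fixed in Lemma~\ref{lem:mono} before $\eta$. For $\lambda>\lambda_0$, we write $P_\lambda=\sum Q$ by rescaling a fixed finite smooth partition. The symbol of each $Q$ is supported in a disc of radius $\eps_0\lambda$ centred in $\{\lambda/2\le|\xi|\le2\lambda\}$. With $\boU:=|D|(\kappa-\Delta)^{-1/2}$, we set
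$$U:=\Phi_\lambda P'_\lambda u,\qquad z_\lambda^Q:=Q(\re U+i\,\boU\im U),\qquad|z_\lambda|:=\sum_Q|z_\lambda^Q| .$$
These functions are smooth in space and Lipschitz in time with values in $L^2$. This justifies the computations below for any solution.

To measure the source terms, we introduce
$$B_\mu(\phi):=\sup_{y\in\R^2}\|g_\mu(\cdot-y)\,\phi\|_2,\qquad\boB_\lambda(\phi):=\sum_\mu\min\Big\{1,\frac\lambda\mu\Big\}B_\mu(\phi).$$
We say that $F$ is \emph{cubic of size $S$} if $\||F||\phi|\|_1\le CS\,\boB_\lambda(\phi)$ for all $\phi$. This property is preserved by space translations, hence by convolution with kernels bounded in $L^1$. By the H\"older inequality, a sum $\sum_\mu\min\{1,\lambda/\mu\}\,\widetilde g_\mu h_\mu f$ is cubic of size $\delta\|f\|_4$.

\begin{lem}\label{lem:eq}
The function $z=z_\lambda^Q$ solves
\begin{equation}\label{eq:z}
i\partial_tz-Hz=2iA_j\partial_jz+i(\partial_jA_j)z+F .
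\end{equation}
In Case I, $F$ and $(\partial_jA_j)z$ are cubic of size $\delta^2$. In Case II, each of them is the sum of a cubic term of size $\|u\|_4$ and of a term bounded in $L^{4/3}(I\times\R^2)$ by $C\lambda\|u\|_4^2$.
\end{lem}

\begin{proof}
We call a term admissible if it has the property claimed for $F$. We drop the index $\lambda$ from $\Phi$, $n$ and $d$, and we set $\zeta:=P'_\lambda u=K*u$ and $D_\alpha:=\partial_\alpha-iA_\alpha$. By \eqref{eq:conn},
\begin{equation}\label{eq:cov}
\begin{split}
iD_tU+D_jD_jU={}&i\Phi\partial_t\zeta+\Phi\Delta\zeta-(n\cdot\zeta)(i\Phi\partial_tn+\Phi\Delta n)\\
&-\big(2n\cdot\partial_j\zeta+\partial_jn\cdot\zeta\big)\Phi\partial_jn .
\end{split}
\end{equation}
We write each convolution as an integral in $y$. In these integrals $\Phi$ and $n$ are evaluated at $x$, and $m$, $m'$, $u$ and $r$ at $x-y$. Since $m=n+d$ and $|m|=|n|=1$,
\begin{equation}\label{eq:normal}
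n\cdot d=-\tfrac12|d|^2,\qquad n\cdot\partial_jm=-d\cdot\partial_jm,\qquad|n\cdot u|\le|d||u|+r .
\end{equation}
The last inequality controls $n\cdot\zeta$ and $n\cdot\partial_j\zeta$ in \eqref{eq:cov}.

To compute $\Phi\partial_t\zeta$, we use \eqref{eq:u} and put the outer derivatives on $K$. We have $\Phi(m\times u)=-i\Phi u+\Phi(d\times u)$, and the contribution of $-i\Phi u$ cancels $\Phi\Delta\zeta$ in \eqref{eq:cov}. By \eqref{eq:null} and \eqref{eq:normal},
$$|\Phi(d\times u)|\lesssim|d|\big(|d||u|+r\big),\qquad|\Phi(\partial_jm\times u)|\lesssim|\nabla m|\big(|d||u|+r\big).$$

We turn to the anisotropy. Set $b:=(u_3m+m_3u)\times e_3$ and
$$\rho:=|d|+|e_3\cdot n_{\lambda_0}|+\sum_{\lambda_0<\mu\le\lambda}|n_\mu-n_{\mu/2}| .$$
The function $\rho$ bounds $|n_3|$ and $|m_3|$, and it satisfies the first two estimates given for $\lambda|d|$ in \eqref{eq:d}. We claim that
\begin{equation}\label{eq:aniso}
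|i\Phi b-\re(\Phi u)|\lesssim\rho^2|u|+\rho\, r .
\end{equation}
This is obvious unless $\rho$ is small. In that case, the broken geodesic through $n_{\lambda_0},\dots,n_\lambda$ has length $O(\rho)$, and $A^\flat=O(\rho)$ along it. Hence $\Phi=\Phi^\flat(n)+O(\rho^2)$, and we may replace $\Phi a$ by $(f_3(n)\cdot a,0,0,0)$. Now $b_3=0$ and $n\cdot b=O(\rho|u|)$, while
$$(e_3\times n)\cdot b=-u_3(n\cdot m-n_3m_3)-m_3(n\cdot u-n_3u_3).$$
By \eqref{eq:normal}, both $if_3(n)\cdot b$ and $\re(f_3(n)\cdot u)=u_3-n_3\,n\cdot u$ are equal to $u_3+O(\rho^2|u|+\rho r)$. This proves \eqref{eq:aniso}.

Let $G:=|\nabla m|$ in Case I, and $G:=|\nabla m|+|\nabla m'|+|m_3|+|m'_3|$ in Case II. In the second case $m'-n=d-u$, so $|n\cdot\partial_ju|\le(|d|+|u|)G$. By \eqref{eq:null}, the terms of the bracket in \eqref{eq:u} then satisfy
$$|\Phi(u\times\partial_ju)|\lesssim G\big(|d||u|+r\big),\qquad|u_3\Phi(u\times e_3)|\lesssim G\big(\rho|u|+r\big).$$
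Altogether, we have proved that
\begin{align*}
|iD_tU+D_jD_jU-\kappa\re U|\lesssim{}&|\nabla n|^2|\zeta|\\
&+\int k_\lambda(y)\big[(\lambda|d|+\rho)|u|+\lambda r\big]\big[\lambda|d|+\rho+h_\lambda+G\big]\,dy .
\end{align*}
By \eqref{eq:d}, the right-hand side is admissible: the terms containing $r$ are estimated in $L^{4/3}$, and the others are cubic. Expanding the covariant derivatives and using \eqref{eq:A2}, we find
$$i\partial_tU+\Delta U-\kappa\re U=2iA_j\partial_jU+F_1=:F_2,$$
with $F_1$ admissible. Separating real and imaginary parts gives
$$i\partial_tz-Hz=Q(\boU\re F_2+i\im F_2).$$

We have $\|\nabla U\|_4\lesssim\lambda\|u\|_4$, and the kernel of $Q(\boU-1)$ is $O(\lambda^{-2}k_\lambda)$. By \eqref{eq:A2}, replacing $\boU$ by $1$ in the last right-hand side, or in $A_j\partial_jz$, creates an admissible error. Finally, the commutator $[Q,A_j]\partial_jU$ is bounded, up to a constant, by
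$$\int_0^1\!\!\int k_\lambda(y)\,|\nabla A_j|(x-\theta y)\,\lambda^{-1}|\partial_jU|(x-y)\,dy\,d\theta .$$
This term and $(\partial_jA_j)z$ are admissible by \eqref{eq:A2}.
\end{proof}

Conversely, the functions $z_\lambda^Q$ control $P_\lambda u$.

\begin{lem}\label{lem:rec}
In both cases,
\begin{equation}\label{eq:rec1}
|P_\lambda u|\lesssim k_\lambda*|z_\lambda|+y_\lambda^*\big(k_\lambda*|u|^2\big)^{1/2}+k_\lambda*r .
\end{equation}
In Case I, we also have
\begin{equation}\label{eq:rec2}
|P_\lambda u|\lesssim k_\lambda*|z_\lambda|+\eta\,k_\lambda*|P'_\lambda u|+\lambda\int k_\lambda(y)|d_\lambda(\cdot,y)|^2dy .
\end{equation}
\end{lem}

\begin{proof}
We start from $|P_\lambda u|\le|\Phi P_\lambda u|+|n\cdot P_\lambda u|$. Inverting $\boU$ gives $|P_\lambda U|\lesssim k_\lambda*|z_\lambda|$. Since $P_\lambda=P_\lambda P_\lambda'$,
$$|\Phi P_\lambda u-P_\lambda U|\lesssim\lambda^{-1}\|\nabla\Phi\|_\infty\,k_\lambda*|P_\lambda'u|,$$
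which we estimate by \eqref{eq:A2}. For the normal component, \eqref{eq:normal}, \eqref{eq:d}, \eqref{eq:oy} and the Cauchy-Schwarz inequality give \eqref{eq:rec1}. In Case I, if $K$ is the kernel of $P_\lambda$, we also have
$$n\cdot P_\lambda\partial_km=\int\partial_kK(y)\,n\cdot d\,dy=-\frac12\int\partial_kK(y)|d|^2dy,$$
which gives \eqref{eq:rec2}.
\end{proof}

\subsection{A monotonicity formula and the bilinear estimates}

We call \emph{$\lambda$-wave} a solution $z$ of an equation of the form \eqref{eq:z}, whose frequencies lie in one of the discs above, and for which the matrices $A_j$ are Hermitian, Lipschitz in space, and satisfy $\|A_j\|_\infty\lesssim\eta\lambda$. We set
$$N(z)^2:=\|z\|_{L^\infty L^2}^2+\||F||z|\|_1 .$$
The only examples we need are the functions $z_\lambda^Q$ and the free waves, for which $A_j=F=0$.

\begin{lem}\label{lem:mono}
Let $\eps_0$ and $\eta$ be small enough, and let $z$ be a $\lambda$-wave. Let $Z$ be Lipschitz on $I$ with values in $L^2$, with frequencies in $\{|\xi|\le4\mu\}$. Assume that, in any orthonormal coordinates, the density $\varrho':=\int|Z|^2dx_2$ satisfies
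$$\partial_t\varrho'+\partial_1j'=f',\qquad|j'|\le\eps_0\lambda\,\widetilde{\varrho'},\qquad\|Z\|_{L^\infty L^2}^2+\|f'\|_{L^1(I\times\R)}\le N'^2 .$$
Then
$$\sup_y\big\||Z(\cdot-y)|\,|z|\big\|_2\lesssim\Big(\frac\mu\lambda\Big)^{1/2}N'N(z).$$
The assumption holds with $N'=2N(Z)$ when $Z$ is a $\mu$-wave and $\mu/\lambda$ is less than an absolute constant.
\end{lem}

\begin{proof}
Choose coordinates in which the centre $\xi^0$ of the disc lies on the positive first axis, and set $\varrho:=\int|z|^2dx_2$. Since the $A_j$ are Hermitian, the magnetic terms contribute the divergence $2\partial_j\langle A_jz,z\rangle$ to $\partial_t|z|^2$. Therefore
$$\partial_t\varrho+\partial_1j=f,\qquad\|f\|_{L^1}\le2N(z)^2,\qquad j=j_0-2\int\langle A_1z,z\rangle\,dx_2 .$$
Here $j_0$ is the sesquilinear expression in $\hat z(\xi_1,\xi_2)$ and $\hat z(\xi_1',\xi_2)$ with symbol
\begin{equation}\label{eq:flux}
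\frac{H(\xi_1,\xi_2)-H(\xi_1',\xi_2)}{\xi_1-\xi_1'}=\int_0^1\partial_1H\big(\theta\xi_1+(1-\theta)\xi_1',\xi_2\big)\,d\theta .
\end{equation}

Let $V:=\partial_1H(\xi^0)$, so that $V\ge2|\xi^0|\ge\lambda$. After a smooth cutoff at scale $\eps_0\lambda$, the difference between this symbol and $V$ has a kernel of $L^1$ norm $O(\eps_0\lambda)$. The Cauchy-Schwarz inequality in $x_2$ then gives
$$|j-V\varrho|\lesssim(\eps_0+\eta)\lambda\,\widetilde\varrho .$$
For a $\mu$-wave, the same computation in arbitrary coordinates gives $|j'|\lesssim\mu\widetilde{\varrho'}$. This proves the last assertion of the lemma.

For $s\in\R$, we have
\begin{align*}
\frac{d}{dt}\iint_{a>a'}\varrho(a)\varrho'(a'+s)\,da\,da'={}&\int\big(j(a)\varrho'(a+s)-\varrho(a)j'(a+s)\big)\,da\\
&+\iint_{a>a'}\big(f(a)\varrho'(a'+s)+\varrho(a)f'(a'+s)\big)\,da\,da' .
\end{align*}
Let $J:=\sup_s\int_I\int\varrho(a)\varrho'(a+s)\,da\,dt$, which is finite by the Bernstein inequality. Integrating in time and taking the supremum in $s$, we get
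$$\lambda J\lesssim N(z)^2N'^2+(\eps_0+\eta)\lambda J .$$
Hence $J\lesssim\lambda^{-1}N(z)^2N'^2$. We conclude by the Bernstein inequality in $x_2$, which gives $\sup_{x_2}|Z|^2\lesssim\mu\varrho'$.
\end{proof}

For $\mu>\lambda_0$, let $N_\mu$ be the maximum of the numbers $N(z_\mu^Q)$ in Case I, over $k$ and $Q$. We also set $N_{\lambda_0}:=\sE+\delta^2$. Lemma~\ref{lem:eq} and the H\"older inequality give the crude bound $N_\mu^2\le C(1+\log\mu)$, so that $N^*$ is finite.

The next lemma transfers Lemma~\ref{lem:mono} to the dyadic pieces of $m$ itself.

\begin{lem}\label{lem:bil}
Let $z$ be a $\lambda$-wave with $\lambda>\lambda_0$. For all $\mu$,
$$B_\mu(z)\le CW_\mu,\qquad W_\mu:=\Big(\frac\mu\lambda\Big)^{1/2}N_\mu^*\,N(z)+\Big(\frac\mu\lambda\Big)^{3/4}l_\lambda^*\,\|z\|_4 .$$
In particular, $\boB_\lambda(z)\le C\big(N_\lambda^*N(z)+l_\lambda^*\|z\|_4\big)$.
\end{lem}

\begin{proof}
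We may assume that $z\ne0$. The ratio $W_\nu/W_\mu$ is at most $(\nu/\mu)^{3/8}$ for $\nu\le\mu$, and at most $(\nu/\mu)^{3/4}$ for $\nu\ge\mu$. Hence
\begin{equation}\label{eq:W}
\sum_\nu\min\Big\{1,\frac\mu\nu\Big\}W_\nu\lesssim W_\mu,
\end{equation}
and the second assertion follows from the first one.

Let $C_1$ be a large constant depending on $\max\{\sE,1\}$. For $\mu\ge\lambda/C_1$, the estimate follows from $B_\mu(z)\lesssim l_\mu\|z\|_4$. Thus $Y:=\sup_\mu B_\mu(z)/W_\mu$ is finite.

For $\lambda_0<\mu<\lambda/C_1$, we use \eqref{eq:rec2} at frequency $\mu$. Lemma~\ref{lem:mono} applies to its first term. By \eqref{eq:d}, its last term is $O\big(\eta\mu(\int k_\mu|d_\mu|^2dy)^{1/2}\big)$. Using \eqref{eq:d} again and \eqref{eq:W}, we obtain
$$B_\mu(z)\lesssim\Big(\frac\mu\lambda\Big)^{1/2}N_\mu N(z)+\eta\sum_\nu\min\Big\{1,\frac\mu\nu\Big\}B_\nu(z)\lesssim(1+\eta Y)W_\mu .$$

It remains to treat $\mu=\lambda_0<\lambda/C_1$. In situation (a), we apply Lemma~\ref{lem:mono} to $Z=P_{\le\lambda_0}(\nabla m,m_3)$ with $j'=0$. Since $\|\partial_tZ\|_{L^2}\le C\sE$ and $|I|\le1$, we have $N'\le C\sE$. Hence $B_{\lambda_0}(z)\le CW_{\lambda_0}$.

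In situation (b), we take $Z=(Z_0,Z'):=P_{\le R}(\langle D\rangle v,w)$. By \eqref{HLL},
$$\partial_tZ_0=-\langle D\rangle\dv Z',\qquad\partial_tZ'=-\langle D\rangle\nabla Z_0+P_{\le R}\boN .$$
This is a symmetric system with a smooth symbol, and its flux is given by the matrix version of \eqref{eq:flux}. Therefore $|j'|\le C_R\,\widetilde{\varrho'}$, while $N'\lesssim R(\sE+\delta^2)$ by \eqref{eq:psi}. If $C_1$ is large compared with $C_R$, Lemmas~\ref{lem:low} and~\ref{lem:mono} give
$$B_1(z)\lesssim(1+\sE)R^{3/2}W_1+\sE\sum_{\nu>R/4}\frac{B_\nu(z)}\nu\lesssim\big((1+\sE)R^{3/2}+\sE R^{-1/4}Y\big)W_1 .$$
We choose $\eta$ small, $R$ large in terms of $\max\{\sE,1\}$, and then $C_1$. This leads to $Y\le C+Y/2$.
\end{proof}

We can now estimate the solutions of \eqref{eq:z}. Set
$$\Sigma_\lambda:=1+\sum_{\mu\le\lambda}(N_\mu^*)^2,\qquad S_\lambda:=\begin{cases}\delta^2(N_\lambda^*+l_\lambda^*)&\text{in Case I},\\[2pt] \|u\|_4(N_\lambda^*+l_\lambda^*)+\lambda\|u\|_4^2&\text{in Case II}.\end{cases}$$

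\begin{lem}\label{lem:lin}
The function $z=z_\lambda^Q$ satisfies
\begin{align}
N(z)^2&\le C\Big(\|P_\lambda'u(t_0)\|_{L^2}^2+S_\lambda\big(N(z)+\|z\|_4\big)\Big),\label{eq:lin1}\\
\|z\|_{V^2}&\le C\Big(\|P_\lambda'u(t_0)\|_{L^2}+S_\lambda+\Sigma_\lambda\big(N(z)+\delta\|z\|_4\big)\Big).\label{eq:lin2}
\end{align}
\end{lem}

\begin{proof}
The magnetic terms conserve the $L^2$ norm, so $N(z)^2\le\|z(t_0)\|_{L^2}^2+3\||F||z|\|_1$. Lemmas~\ref{lem:eq} and~\ref{lem:bil} give \eqref{eq:lin1}.

For \eqref{eq:lin2}, it is enough by duality to test the right-hand side of \eqref{eq:z} against
$$\phi=\sum_k1_{[s_k,s_{k+1})}(t)\,e^{-itH}\phi_k,\qquad\sum_k\|\phi_k\|_{L^2}^2\le1,$$
where the $\phi_k$ have their frequencies in the same disc as $z$. We have $\|\phi\|_4\lesssim1$. Applying Lemma~\ref{lem:bil} to each free wave and summing the squares, we also have
$$B_\mu(\phi)\le C\Big(\frac\mu\lambda\Big)^{1/2}\Big(N_\mu^*+\Big(\frac\mu\lambda\Big)^{1/4}l_\lambda^*\Big).$$
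By Lemma~\ref{lem:eq}, the contributions of $F$ and $(\partial_jA_j)z$ are at most $CS_\lambda$. For the remaining term, we use \eqref{eq:A1}, \eqref{eq:W} and $|\nabla z|\lesssim\lambda\widetilde z$ to write
\begin{align*}
\big\||A_j\partial_jz|\,|\phi|\big\|_1&\le C\sum_{\mu\le\lambda}\frac\lambda\mu B_\mu(\phi)\sum_{\nu\le\mu}B_\nu(z)\\
&\le C\sum_{\mu\le\lambda}\Big(N_\mu^*+\Big(\frac\mu\lambda\Big)^{1/4}\delta\Big)\Big(N_\mu^*N(z)+\Big(\frac\mu\lambda\Big)^{1/4}\delta\|z\|_4\Big).
\end{align*}
By the Cauchy-Schwarz inequality, this is at most $C\Sigma_\lambda(N(z)+\delta\|z\|_4)$.
\end{proof}

\begin{remark}
The factor $\Sigma_\lambda$ is large when the energy is large, but it does not occur in \eqref{eq:lin1}. This is what allows us to close the estimates for large data.
\end{remark}

\subsection{Proof of Proposition \ref{prop:env}}

We are in Case I, and we first show that
\begin{equation}\label{eq:yN}
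y^*\lesssim N^* .
\end{equation}
By \eqref{eq:osc1}, the gradient part of $g_\mu$ is $O(\eta\mu)$ in $L^\infty$, hence $O((\eta\mu y_\mu)^{1/2})$ in $L^4(\R^2)$. Summing in \eqref{eq:d}, we get
$$\lambda\|d_\lambda(\cdot,y)\|_{L^4}^2\lesssim(1+\lambda|y|)^2\,\eta\, y_\lambda^* .$$
Therefore \eqref{eq:rec2} gives $y_\lambda\lesssim N_\lambda+\eta y_\lambda^*$ for $\lambda>\lambda_0$. Since $y_{\lambda_0}\lesssim N_{\lambda_0}$ and $y$ is bounded, \eqref{eq:yN} follows for $\eta$ small.

Next, $\|z_\lambda^Q\|_4\lesssim l_\lambda^*$ and $\|P_\lambda'\nabla m(t_0)\|_{L^2}\lesssim c_\lambda$. Hence \eqref{eq:lin1} gives
$$N_\lambda\le Cc_\lambda+C\delta(N_\lambda^*+l_\lambda^*),$$
which also holds for $\lambda=\lambda_0$. We take envelopes and absorb $C\delta N^*$. With $\gamma_\lambda:=c_\lambda+\delta l_\lambda^*$, this yields
\begin{equation}\label{eq:Ng}
N_\lambda^*\le C\gamma_\lambda .
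\end{equation}
By \eqref{eq:lin2}, \eqref{eq:V2}, \eqref{eq:rec1} and \eqref{eq:yN}, we then have, for $\lambda>\lambda_0$,
\begin{equation}\label{eq:lg}
\|z_\lambda^Q\|_{V^2}+l_\lambda\le C\,\Sigma_\lambda\gamma_\lambda .
\end{equation}

We bound $\Sigma_\Lambda$ by induction on $\Lambda$. Assume that $\Sigma_\Lambda\le M$. We use \eqref{eq:lg} for the frequencies in $(\lambda_0,\Lambda]$, and $l_\mu\lesssim\delta$ for the other ones. For $\lambda\le\Lambda$, this gives
$$l_\lambda^*\le CM\gamma_\lambda+C\delta\big(\lambda^{-\sigma}+(\lambda/\Lambda)^\sigma\big).$$
If $CM\delta_0\le1/2$, it follows that
\begin{equation}\label{eq:gamma}
\gamma_\lambda\le2c_\lambda+C\delta^2\big(\lambda^{-\sigma}+(\lambda/\Lambda)^\sigma\big),\qquad\lambda\le\Lambda .
\end{equation}
By \eqref{eq:Ng}, we then have $\Sigma_\Lambda\le M_0$, where $M_0$ depends on $\max\{\sE,1\}$ and $\lambda_0$, but not on $M$. By \eqref{eq:Ng} again, we may assume that $\Sigma_{\lambda_0}\le M_0$. Since $\Sigma_{2\Lambda}\le3\Sigma_\Lambda$, the induction closes with $M=3M_0$, once $\delta_0$ is chosen accordingly.

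Letting $\Lambda\to\infty$ in \eqref{eq:gamma} and in the preceding inequality, we conclude that
\begin{equation}\label{eq:final}
\Sigma_\lambda\le C,\qquad\gamma_\lambda\le C\big(c_\lambda+\delta^2\lambda^{-\sigma}\big),\qquad l_\lambda^*\le C\big(c_\lambda+\delta\lambda^{-\sigma}\big).
\end{equation}
Estimate \eqref{eq:env1} follows from \eqref{eq:oy} and \eqref{eq:yN}--\eqref{eq:lg}. Finally, the Bernstein inequality and \eqref{eq:V2} give $\|z_\lambda^Q\|_{L^{20/9}L^\infty}\lesssim\lambda^{1/10}\|z_\lambda^Q\|_{V^2}$, and \eqref{eq:env2} follows from \eqref{eq:rec1}. \qed

\subsection{Proof of Proposition \ref{prop:diff}}

There is nothing to prove unless $u=m-m'$ belongs to $L^2$ at time $t_0$, so we are in Case II. We write $\|\cdot\|:=\|\cdot\|_{L^\infty L^2}+\|\cdot\|_4$ and $Y:=\|u\|$. This number is finite, and we may assume that it is positive. Since $\sE\ge1$, the estimates \eqref{eq:yN}, \eqref{eq:Ng} and \eqref{eq:final} give
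$$\Sigma_\lambda\le C,\qquad y_\lambda^*+N_\lambda^*+l_\lambda^*\le Cc_\lambda .$$

Let $z=z_\lambda^Q$. For $\delta_0$ small, \eqref{eq:lin2} and \eqref{eq:V2} yield $\|z\|_4\le C(\|P_\lambda'u(t_0)\|_{L^2}+S_\lambda+N(z))$. Combining this with \eqref{eq:lin1}, we obtain
$$N(z)+\|z\|_4\le C\big(\|P_\lambda'u(t_0)\|_{L^2}+S_\lambda\big).$$
We also have $k_\lambda*r\le\lambda Y(k_\lambda*|u|^2)^{1/2}$. Hence \eqref{eq:rec1} gives
\begin{equation}\label{eq:diff1}
\|P_\lambda u\|\le C\big(\|P_\lambda'u(t_0)\|_{L^2}+c_\lambda Y+\lambda Y^2\big).
\end{equation}

The last term loses one derivative, so we use \eqref{eq:diff1} only below a frequency of order $1/Y$. Given $\theta\in(0,1)$, let $\Lambda$ be the largest power of two such that $\Lambda Y\le\theta$ if this number exceeds $\lambda_1$, and let $\Lambda=\lambda_1$ otherwise. In both cases $\Lambda^{-1}\le2Y/\theta$. By \eqref{eq:diff1} and the Littlewood-Paley inequality,
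$$\|(P_{\le\Lambda}-P_{\le\lambda_1})u\|\le C\big(\|u(t_0)\|_{L^2}+\eps_1Y+\theta Y\big).$$
Above $\Lambda$, we apply \eqref{eq:env1} to $m$ and $m'$ separately, which gives
$$\|P_{>\Lambda}u\|\le\frac{C\eps_1}{\Lambda}\le\frac{2C\eps_1}{\theta}\,Y .$$

Below $\lambda_1$, we write \eqref{eq:u} as
$$\partial_tu=-\Delta(m\times u)+\partial_j\big((\partial_jm+\partial_jm')\times u\big)+O(|u|).$$
The Bernstein inequality gives $\|\partial_tP_{\le\lambda_1}u\|_{L^2}\le C\lambda_1^2Y$, and therefore
$$\|P_{\le\lambda_1}u\|\le C\|u(t_0)\|_{L^2}+C\big(\lambda_1^2T_1+(\lambda_1^2T_1)^{1/4}\big)Y .$$
We add the three estimates and choose successively $\theta$, $\eps_1$ and $T_1$ small enough. This leads to $Y\le C\|u(t_0)\|_{L^2}+Y/2$, and completes the proof. \qed

\end{document}
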